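\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Image}{Im}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oY}{\overline{Y}}

\begin{document}

\title{Witt-rationality of $F$-rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $F$-rational varieties over a perfect field have $W\cO$-rational
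singularities, in all dimensions and with no condition on the singular locus.
This answers a question which goes back to Blickle and Esnault. The proof
uses a parameter test element, and a stabilizing chain reminiscent of the one used by Katzman to study
indices of nilpotency.

We also obtain a criterion, in terms of fibres, for the direct images of the sheaf
of Witt vectors to be killed by a power of $p$, and we show that birational projective
$F$-rational varieties over $\FF_q$ have the same number of points modulo $q$.
\end{abstract}

\maketitle

\section{Introduction}

We begin by recalling the two classes of singularities which this paper compares.
Let $S$ be a Noetherian domain of prime characteristic $p$. The \emph{tight closure}
$J^*$ of an ideal $J\subseteq S$ consists of those $z\in S$ for which some $g\neq 0$
satisfies $gz^{p^e}\in J^{[p^e]}$ for all large $e$. One calls $S$ \emph{$F$-rational}
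if ideals generated by parameters are tightly closed. A variety (an integral separated
scheme of finite type over a field) is $F$-rational if its affine open sets are.
Such varieties are normal and Cohen--Macaulay \cite{HH}, and Smith \cite{Sm} showed that
they are pseudo-rational.

The second class comes from arithmetic. Over a finite field $\FF_q$ the cohomology of
the structure sheaf determines the number of points of a proper variety modulo $p$, while
the cohomology of the sheaf $W\cO$ of Witt vectors determines it modulo $q$
\cite{BBE}. This led Blickle and Esnault \cite{BE}, and then Chatzistamatiou and R\"ulling
\cite{CR}, to define rational singularities by means of $W\cO$.
Let $X$ be a normal variety over a perfect field $k$. A \emph{quasi-resolution} of $X$
is a projective surjection $\pi:Y\to X$ such that $Y$ is a normal variety,
$k(Y)/k(X)$ is finite and purely inseparable, and some smooth variety maps finitely
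onto $Y$. Projective resolutions are examples, and quasi-resolutions always exist
\cite{dJ2}. One says that $X$ has \emph{$W\cO$-rational singularities} if
$R^i\pi_*W\cO_Y\otimes\QQ=0$ for all $i>0$ and all quasi-resolutions $\pi$.
This implies Witt-rationality in the sense of \cite{BE}; see \cite[\S4.4]{CR}.

The question whether $F$-rational singularities are Witt-rational goes back to
\cite{BE}. The best result known to me is due to Baudin \cite{Ba}. He proved that they
are $\QQ_p$-rational, which is the part of the assertion that concerns slope zero, and
that they are Witt-rational when the variety is projective with isolated singularities.
One cannot expect to reach the general case by taking hyperplane sections, since
Bertini's theorem fails for $F$-rationality \cite{PS}.

The purpose of this paper is to answer the question in full. We show in Theorem
\ref{main} that \emph{every $F$-rational variety over a perfect field has
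$W\cO$-rational singularities}, and indeed that one power of $p$ kills all the sheaves
$R^i\pi_*W\cO_Y$ with $i>0$. Resolution of singularities is not assumed.

Our use of a stabilizing chain echoes Katzman's work on parameter test ideals \cite{K}. There a
Frobenius map on a module which is not finitely generated is controlled by a chain of
ideals, obtained by extracting $p$th roots. The step at which the chain stabilizes bounds
the nilpotency of all elements at once, and, following Sharp \cite{Sh}, the parameter
test ideal appears as a common annihilator of Frobenius-stable submodules.
We work with the Verschiebung $V$ alongside Frobenius, and rely on
the identity $[a]V=V[a^p]$: an element which kills one layer of the $V$-adic
filtration needs only its $p$th root to kill the next layer, so its square kills all
layers together. In section \ref{torsion} we combine this with a stabilizing chain to
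bound torsion independently of the length of the Witt vectors. In section \ref{test} we
apply it to a parameter test element. The remaining ingredient, in section
\ref{smooth}, is a vanishing theorem for smooth varieties. Its proof combines an
argument of Steenbrink \cite{St} with slope estimates in the manner of Esnault \cite{E}.

One by-product has nothing to do with singularities: Theorem \ref{fibres} shows that
a proper map is acyclic for $W\cO$, up to a fixed power of $p$, as soon as its fibres are
rationally acyclic. Another is an extension to $F$-rational varieties of Ekedahl's
theorem \cite{Ek} on the birational invariance of the number of points modulo $q$.

\section{Witt vectors}\label{witt}

All rings and schemes have characteristic $p$. We write $W(B)$ and $W_n(B)$ for the rings of
Witt vectors of $B$, and $[a]$ for the Teichm\"uller lift of $a\in B$. For an ideal $J$, the
vectors with all components in $J$ form an ideal $W(J)$. We shall constantly use the rules
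\[
FV=VF=p,\qquad [a]V=V[a^p],\qquad F[a]=[a^p]F .
\]
A group or a sheaf is \emph{bounded} if it is killed by a power of $p$.

The ideal $W(fB)$ is usually much larger than $[f]W(B)$. The following presentation
relates the two.

\begin{lem}\label{presentation}
Let $f\in B$ and let $P=\prod_{n\geq0}W(B)$. Define $\alpha:P\to P$ and
$\beta:P\to W(fB)$ by
\[
\alpha(y)_n=Vy_n-[f^{p-1}]y_{n-1}\quad(y_{-1}=0),\qquad
\beta(x)=\sum_{n\geq 0}V^n([f]x_n).
\]
Then $\alpha$ is injective, $\beta$ is surjective and $\beta\alpha=0$. The group
$\Ker\beta/\Image\alpha$ is killed by $p$, and it vanishes if $f$ is a nonzerodivisor.
\end{lem}

\begin{proof}
The map $\alpha$ is injective because $V$ is, and $\beta\alpha=0$ because
$[f]V=V[f^p]$. Given $x\in P$, define $b_n\in B$ and $y_n\in W(B)$ recursively by
$x_n+[f^{p-1}]y_{n-1}=[b_n]+Vy_n$. Then $x=([b_n])_n+\alpha(y)$, and
$\beta(x)$ is the Witt vector $(fb_0,fb_1,\dots)$. So $\beta$ is surjective. If
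$\beta(x)=0$ then all $fb_n$ vanish, and hence
$p\,([b_n])_n=(V[b_n^p])_n=\alpha\big(([b_n^p])_n\big)$. If moreover $f$ is a
nonzerodivisor, all $b_n$ vanish.
\end{proof}

Let $T$ be a separated scheme of finite type over a perfect field. Embed $T$ as an open
subset of a proper scheme $\overline{T}$, let $\cI$ be a coherent ideal whose zero set is
$\overline{T}\setminus T$, and put
\[
\bH^i(T)=H^i(\overline{T},W\cI)\otimes\QQ .
\]
Berthelot, Bloch and Esnault proved that $\bH^i(T)$ does not depend on these choices, and
that it is functorially isomorphic to the part of slope $<1$ of the rigid cohomology
$H^i_{\mathrm{rig},c}(T)$ with compact supports \cite[Theorem 1.1 and \S2]{BBE}.
In particular $\bH^*$ is contravariant for proper maps, $F$ acts bijectively on it, and a closed
subscheme $T'\subseteq T$ gives a long exact sequence relating $\bH^*(T\setminus T')$,
$\bH^*(T)$ and $\bH^*(T')$. We also recall that the slopes of
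$H^i_{\mathrm{rig},c}(T)$ are non-negative \cite{CL}.

\begin{lem}\label{cover}
If $Y'\to Y$ is a finite surjection of varieties and $Y$ is normal, then
$\bH^i(Y)\to\bH^i(Y')$ is injective.
\end{lem}

\begin{proof}
We may replace $Y'$ with the normalization of $Y$ in a finite normal extension of its
function field; let $G$ be the automorphism group of this extension. Choose a normal
compactification of $Y$, let $h$ be its normalization map in the same extension, and let
$\cI$, $\cI'$ be the reduced ideals of the two boundaries. For large $e$ the operator
$F^e\sum_{\sigma\in G}\sigma$ maps $h_*W\cI'$ to $W\cI$. On $W\cI$ it equals
$|G|F^e$, which acts bijectively on $\bH^i(Y)$.
\end{proof}

\section{A uniform annihilator of torsion}\label{torsion}

\emph{In this section and the next, $A$ is an $F$-finite Noetherian ring and $Y$ is a proper
$A$-scheme with a fixed finite affine open cover.}

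For an $A$-algebra $A'$ let $K(A')$ be the augmented alternating \v{C}ech complex
\[
W(A')\to \check{C}^0(Y_{A'},W\cO)\to\check{C}^1(Y_{A'},W\cO)\to\cdots,
\]
starting in degree $-1$. It represents the cone of $W(A')\to R\Gamma(Y_{A'},W\cO)$.
Define $K_n(A')$ in the same way with $W_n$ in place of $W$, and let $H^i(A')$ and
$H^i_n(A')$ be the cohomology groups of these complexes. Only finitely many $i$ occur.
There are exact sequences
\begin{equation}\label{seq}
0\to K_{n-m}\xrightarrow{V^m}K_n\to K_m\to0,\qquad
0\to K\xrightarrow{V^m}K\to K_m\to0,
\end{equation}
and, since $K=\varprojlim K_n$ with surjective transition maps,
\begin{equation}\label{milnor}
0\to{\varprojlim}^1H^{i-1}_n\to H^i\to\varprojlim H^i_n\to0 .
\end{equation}
By (\ref{seq}) and $F$-finiteness, $H^i_n(A)$ is a finitely generated module over the
Noetherian ring $W_n(A)$. Inverting $[s]$ turns it into $H^i_n(A_s)$.

The next result plays the role of the bound on the index of nilpotency in \cite[\S4]{K}.

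\begin{prop}\label{uniform}
Assume that $A$ is a domain with fraction field $\kappa$, and let
\[
T^i_n=\Ker\big(H^i_n(A)\to H^i_n(\kappa)\big).
\]
There exists a nonzero $f\in A$ such that $[f]T^i_n=0$ for all $i$ and $n$.
\end{prop}

\begin{proof}
It is enough to treat one value of $i$. For $n\geq2$ let
$\delta_n:H^{i-1}_1(\kappa)\to H^i_{n-1}(\kappa)$ be the connecting map of (\ref{seq}).
Its kernel is the image of $H^{i-1}_n(\kappa)$. These kernels form a descending chain of
subspaces of the finite-dimensional $\kappa$-vector space $H^{i-1}_1(\kappa)$, so there is
an $m\geq2$ with $\Ker\delta_n=\Ker\delta_m$ for all $n\geq m$.
Choose $g\neq0$ such that $[g]$ kills the finitely generated modules $T^i_1,\dots,T^i_m$.
We show by induction on $n$ that $[g^2]T^i_n=0$.

Let $n>m$ and $x\in T^i_n$. The image of $[g]x$ in $H^i_m(A)$ is zero, so
$[g]x=V^mw$ for some $w\in H^i_{n-m}(A)$. Put $y=V^{m-1}w\in H^i_{n-1}(A)$. Then
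$[g]x=Vy$, and $y$ maps to zero in $H^i_{m-1}(A)$.

Over $\kappa$ we have $Vy=0$, so the image of $y$ in $H^i_{n-1}(\kappa)$ is $\delta_n(z)$ for
some $z$. Truncation gives $\delta_m(z)=0$, and hence $\delta_n(z)=0$ by the choice of $m$.
Thus $y\in T^i_{n-1}$. Since $p\geq2$, the induction hypothesis gives
\[
[g^2]x=[g]Vy=V([g^p]y)=0 .\qedhere
\]
\end{proof}

\section{A criterion on the fibres}

We first pass from a perfect field to a field which need not be perfect. Some care is needed,
because $H^i$ can have a nonzero kernel under inseparable extensions of the base.

\begin{lem}\label{field}
Assume that $A=\kappa$ is a field, with perfect closure $L$. If $H^i(L)\otimes\QQ=0$, then
$H^i(\kappa)$ is bounded.
\end{lem}

\begin{proof}
Over any $F$-finite field the modules $H^i_n$ have finite length. So (\ref{seq}) and
(\ref{milnor}) show that $H^i$ is $V$-adically separated and complete, and that $H^i/VH^i$
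embeds in $H^i_1$. As in \cite{Se}, it follows that $M=H^i(L)$ is finitely generated over the
Noetherian twisted power series ring $W(L)[[V]]$. The kernels of the powers of $p$ and of $V$ are
submodules. Therefore $p^NM=0$ for some $N$, and the submodule $T\subseteq M$ of elements killed
by a power of $V$ equals $\Ker V^m$ for some $m$.

Now $\Ker V^m$ is the image of the connecting map $H^{i-1}_m(L)\to M$. The source of this
map has finite length and is the direct limit of the groups $H^{i-1}_m(\kappa^{1/p^e})$.
Hence, for some $\kappa'=\kappa^{1/p^e}$, there are $t_1,\dots,t_r\in H^i(\kappa')$
which are killed by $V^m$ and whose images generate $T$ over $W(L)$. Note that $p^mt_j=0$.

Let $x\in H^i(\kappa')$ map into $T$. Its class in $H^i_1(L)=H^i_1(\kappa')\otimes_{\kappa'}L$
is an $L$-linear combination of the classes of the $t_j$, and therefore a $\kappa'$-linear
one. So we may write
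\[
x=\sum_j[a_j]t_j+Vx'\qquad(a_j\in\kappa',\ x'\in H^i(\kappa')).
\]
Then $Vx'$ maps into $T$, hence so does $x'$, and $p^mx=V(p^mx')$. Repeating the argument we
find $p^mx\in\bigcap_nV^nH^i(\kappa')=0$. This applies to every element of $p^NH^i(\kappa')$,
so $H^i(\kappa')$ is bounded.

Finally, the $p^e$th power map of a $\kappa$-algebra $B$ factors naturally through
$B\otimes_\kappa\kappa'$. So the endomorphism $p^e=V^eF^e$ of $H^i(\kappa)$ factors through
$H^i(\kappa')$.
\end{proof}

\begin{thm}\label{fibres}
Write $\pi:Y\to X=\Spec A$. Assume that for every $x\in X$, with $L$ the perfect closure of the
residue field of $x$, the map
\[
W(L)\otimes\QQ\to R\Gamma(Y_L,W\cO)\otimes\QQ
\]
is an isomorphism. Then the cohomology sheaves of the cone of $W\cO_X\to R\pi_*W\cO_Y$ are bounded.
\end{thm}

\begin{proof}
It is enough to show that all $H^i(A)$ are bounded. Indeed, if they are killed by $p^N$,
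then $p^{2N}$ kills all $H^i_n(A)$ by (\ref{seq}), and hence all $H^i_n(A_s)$. So $p^{4N}$ kills
all $H^i(A_s)$ by (\ref{milnor}).

We may assume that $A\neq0$ and, by Noetherian induction, that $H^i(A/\mathfrak{a})$ is bounded
for all $i$ and all nonzero ideals $\mathfrak{a}$. We first find $N$ and $f\neq0$ such that
\begin{equation}\label{kill}
p^N[f]H^i(A)=0\quad\text{for all }i .
\end{equation}
If $A$ is not a domain, choose nonzero $f,g$ with $fg=0$. Since $[f]W(gB)=0$ for every
$A$-algebra $B$, multiplication by $[f]$ on $K(A)$ factors through $K(A/gA)$. This gives
(\ref{kill}). If $A$ is a domain with fraction field $\kappa$, then Lemma \ref{field} and
(\ref{seq}) show that one power $p^a$ kills all $H^i_n(\kappa)$. By Proposition \ref{uniform} there is an
$f_0\neq0$ for which $p^a[f_0]$ kills all $H^i_n(A)$. Now (\ref{milnor}) gives (\ref{kill}) with
$N=2a$ and $f=f_0^2$.

Let $J$ be the kernel of the surjection $K(A)\to K(A/fA)$. By the induction hypothesis it remains to
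show that $J$ has bounded cohomology. Lemma \ref{presentation}, applied in each degree, gives an
injective endomorphism $\alpha$ of the complex $\prod_{n}K(A)$ and a surjection
$\Coker\alpha\to J$ whose kernel is killed by $p$. On the cohomology $\prod_nH^i(A)$
we have $p^N\alpha=p^NV$ by (\ref{kill}). Hence
\[
p^NF\alpha=p^N\alpha F=p^{N+1}
\]
there, and so $p^{N+1}$ kills the kernel and the cokernel of $\alpha$ on cohomology. It follows that
the complexes $\Coker\alpha$ and $J$ have bounded cohomology.
\end{proof}

\section{Parameter test elements and Witt vectors}\label{test}

\emph{Throughout this section $X=\Spec B$ is an affine $F$-rational variety of dimension $d\geq2$ over a
perfect field $k$.}

We need a Cohen--Macaulay compactification of $X$. Choose a Noether normalization
$k[t_1,\dots,t_d]\subseteq B$. As $B$ is Cohen--Macaulay, the Quillen--Suslin theorem provides a
basis $1,b_1,\dots,b_r$ of $B$ over this subring. Let $x_0$ be an indeterminate and put $x_i=t_ix_0$ and
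$P=k[x_0,\dots,x_d]$. If $a$ is at least the degree of every structure constant of the basis, then
\[
S=P\oplus P\,b_1x_0^a\oplus\dots\oplus P\,b_rx_0^a
\]
is a graded subring of $B[x_0]$. It is a domain, it is free over $P$, and $S_{x_0}=B[x_0^{\pm1}]$.

Let $\oX=\Proj S$. This variety is finite and flat over $\mathbb{P}^d$, and $X$ is the complement of the
zero set of the section $x_0$ of the line bundle $\cO(1)$. We have $H^i(\oX,\cO(l))=0$ for
$0<i<d$, and also for $i=0$ if $l<0$. Moreover
\[
\bigoplus_lH^d(\oX,\cO(l))=H^{d+1}_{\mathfrak{n}}(S),\qquad\mathfrak{n}=S_{>0},
\]
compatibly with Frobenius.

\begin{prop}\label{cm}
$\bH^i(X)=0$ for $i<d$.
\end{prop}

\begin{proof}
Take $\cI=x_0\cO(-1)$. The sheaf $W_n\cI$ has a filtration with $n$ quotients isomorphic to $\cO(-1)$, so
$H^i(\oX,W_n\cI)=0$ for $i<d$. Now pass to the limit.
\end{proof}

The ring $S$ need not be $F$-rational, but $S_{x_0}$ is. By a theorem of V\'elez
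\cite[Theorem 3.9]{V}, some power $x_0^c$ is therefore a parameter test element: it multiplies the
tight closure of each ideal generated by parameters into that ideal. The module
$H^{d+1}_{\mathfrak{n}}(S)$ is the direct limit of the modules $S/(x_0^t,\dots,x_d^t)$ along injective
maps. Hence for $\eta\in H^{d+1}_{\mathfrak{n}}(S)$ and $0\neq g\in S$,
\begin{equation}\label{testelement}
gF^e\eta=0\ \text{ for all }e\geq0\quad\Longrightarrow\quad x_0^c\eta=0 .
\end{equation}
In the language of \cite{Sh} and \cite[\S\S6, 8]{K}, $x_0^c$ kills the special annihilator submodules
defined by nonzero ideals. We now lift this statement to Witt vectors.

For $l\in\mathbb{Z}$ let $W\cO(l)$ be the sheaf of Witt vectors $(a_0,a_1,\dots)$ with
$a_n\in\cO(p^nl)$. These are the Teichm\"uller twists of \cite{T}. We have maps
$F:W\cO(l)\to W\cO(pl)$ and $V:W\cO(pl)\to W\cO(l)$, and a homogeneous $g\in S$ gives a map
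$[g]:W\cO(l)\to W\cO(l+\deg g)$. Put $Q_l=H^d(\oX,W\cO(l))$. Because $H^{d-1}(\oX,\cO(l))=0$, the sequence
\[
0\to Q_{pl}\xrightarrow{V}Q_l\to H^d(\oX,\cO(l))\to0
\]
is exact. Also $Q_l$ is the inverse limit of the groups $H^d(\oX,W_n\cO(l))$, so
$\bigcap_nV^nQ_{p^nl}=0$. The following notion is a graded relative of the quasi-tight closure of
\cite{TWY}.

\begin{defi}
Let $Q^*_l$ be the set of all $\xi\in Q_l$ for which there exists a nonzero homogeneous $g\in S$ with
$[g]F^e\xi=0$ for all $e\geq0$. Let $Q^*$ be the union of the sets $Q_l^*$.
\end{defi}

\begin{prop}\label{star}
$[x_0^{2c}]Q^*=0$.
\end{prop}

\begin{proof}
Clearly $[x_0]Q^*\subseteq Q^*$. Also, if $V\xi'\in Q^*$ then $\xi'\in Q^*$, because
$[g]F^eV\xi'=V([g^p]F^e\xi')$ and $V$ is injective.

Let $\xi\in Q^*$. By (\ref{testelement}) its image in $H^{d+1}_{\mathfrak{n}}(S)$ is killed by $x_0^c$. So
$[x_0^c]\xi=V\xi'$ for some $\xi'$, and $\xi'\in Q^*$ by the remarks above. Hence
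\[
[x_0^{2c}]\xi=V([x_0^{pc}]\xi')\in V\big([x_0^{2c}]Q^*\big).
\]
By iteration, $[x_0^{2c}]\xi$ is divisible by every power of $V$, and so it is zero.
\end{proof}

\begin{thm}\label{top}
Let $\pi:Y\to X$ be a proper birational map of varieties. Then $\bH^d(X)\to\bH^d(Y)$ is an isomorphism.
\end{thm}

\begin{proof}
Extend $\pi$ to a proper birational map of varieties $\overline{\pi}:\oY\to\oX$. Pull back $\cO(1)$ to
$\oY$ and put $Q'_l=H^d(\oY,W\cO(l))$. Let $C_n(l)$ be the cone of
$W_n\cO(l)\to R\overline{\pi}_*W_n\cO(l)$. There are exact triangles
\begin{equation}\label{triangle}
C_{n-1}(pl)\xrightarrow{V}C_n(l)\to C_1(l)\to .
\end{equation}

For $b\geq0$, the $b$th cohomology sheaf of $C_1(0)$ is coherent and its support has dimension at most
$d-1-b$; there is no cohomology in negative degrees. This has two consequences. First,
$H^d(\oX,C_1(l))=0$, and hence $H^d(\oX,C_n(l))=0$ for all $n$ and $l$. Second, some nonzero homogeneous
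$h\in S$ kills $H^{d-1}(\oX,C_1(l))$ for all $l$. We claim that $[h^2]$ kills $H^{d-1}(\oX,C_n(l))$ for
all $n$ and $l$. Indeed, for $x$ in this group (\ref{triangle}) gives $[h]x=Vy$, and then
$[h^2]x=V([h^p]y)=0$ by induction on $n$.

The cohomology groups of the sheaves $W_n\cO(l)$ have finite length, so we may pass to the limit. We find
that $Q_l\to Q'_l$ is surjective and that its kernel $N_l$ is killed by $[h^2]$.
Since $FN_l\subseteq N_{pl}$, we have $N_l\subseteq Q^*_l$. Proposition \ref{star} now gives
\begin{equation}\label{N}
[x_0^{2c}]N_l=0\quad\text{for all }l .
\end{equation}

Fix $m\geq\max(1,2c)$. Put $f=x_0^m$, and let $\cI=f\cO(-m)$ on both $\oX$ and $\oY$. On an affine open set
where $\cO(1)$ is trivial, Lemma \ref{presentation} shows that the sections of
\[
0\to\prod_nW\cO(-pm)\xrightarrow{\alpha}\prod_nW\cO(-m)\xrightarrow{\beta}W\cI\to0
\]
form an exact sequence. Computing with \v{C}ech complexes we obtain an exact sequence
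\[
\prod_nQ_{-pm}\xrightarrow{\alpha}\prod_nQ_{-m}\xrightarrow{\beta}H^d(\oX,W\cI)\to0,
\]
and a compatible one on $\oY$. As each $Q_l\to Q_l'$ is surjective, so is the map
$H^d(\oX,W\cI)\to H^d(\oY,W\cI)$, and every element of its kernel has the form $\beta(x)$ with
$x\in\prod_nN_{-m}$. By (\ref{N}), $[f^{p-1}]$ kills each $Fx_n\in N_{-pm}$. Therefore
\[
px=VFx=\alpha(Fx),
\]
and $p\beta(x)=0$. So the kernel is killed by $p$.
\end{proof}

\section{A vanishing theorem for smooth varieties}\label{smooth}

We next prove the counterpart of Proposition \ref{cm} for a smooth variety which is generically finite over
an affine one. For this we use the six operations for overholonomic arithmetic $\mathcal{D}$-modules with
Frobenius structure, on quasi-projective schemes over a perfect field $k$. Write $\one_T$ for the constant
object on $T$, $H^n(T,\mathcal{M})$ for the cohomology of the direct image of $\mathcal{M}$ on
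$\Spec k$, and $H^n(T)=H^n(T,\one_T)$. Besides the adjunctions, proper base change and the localization
triangles, we need the following facts.

\begin{itemize}
\item[(a)] There is a t-structure for which $\one_T[e]$ lies in the heart when $T$ is smooth of dimension $e$.
The functor $f_+$ is right t-exact if $f$ is affine, and $j_!$ is right t-exact if $j$ is an open immersion
\cite[\S1.3]{AC}.
\item[(b)] If $g:T'\to T$ is an alteration of smooth varieties, then $\one_T\to g_+\one_{T'}$ has a
retraction. Indeed, Poincar\'e duality provides a map in the opposite direction, and the composite is
multiplication by $\deg g$, as one checks on an open set over which $g$ is finite and flat \cite[\S1.5]{A2}.
\item[(c)] If $T$ is smooth of dimension $e$, then the $F$-isocrystal $H^n(T)$ is dual to
$H^{2e-n}_{\mathrm{rig},c}(T)(e)$; see \cite{A1}, \cite[\S1.5]{A2} and \cite{AL}. Thus its slopes are the
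numbers $e-\lambda$, where $\lambda$ runs through the slopes of $H^{2e-n}_{\mathrm{rig},c}(T)$. In particular they are
at most $e$.
\end{itemize}

\begin{thm}\label{vanishing}
Let $\pi:Y\to X$ be a projective, generically finite surjection from a smooth variety of dimension $d$ to an
affine variety. Then $\bH^i(Y)=0$ for $i<d$.
\end{thm}

\begin{proof}
Let $n=2d-i>d$. By (c) we must show that the slopes of $H^n(Y)$ are at most $d-1$.

Choose a non-empty principal open set $X^\circ\subseteq X$ over which $\pi$ is finite. Let
$\pi^\circ:Y^\circ\to X^\circ$ be the restriction of $\pi$, and let $j:Y^\circ\to Y$ and $u:X^\circ\to X$ be
the inclusions. By (a), the object
\[
\pi_+j_!\one[d]=u_!\pi^\circ_+\one[d]
\]
lies in degrees $\leq0$. Since $X$ is affine, another application of (a) gives $H^n(Y,j_!\one)=0$.

By \cite[Theorem 4.1]{dJ1} there is an alteration $g:Y'\to Y$, with $Y'$ smooth and quasi-projective, such that
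$Z=g^{-1}(Y\setminus Y^\circ)$ is the support of a strict normal crossings divisor. We claim that
$H^n(Y)\to H^n(Z)$ is injective. If $\xi$ is in the kernel, then its image in
$H^n(Y')=H^n(Y,g_+\one)$ comes from $H^n(Y,j_!j^+g_+\one)$, by the localization triangle on $Y'$.
Applying the retraction in (b), we see that $\xi$ comes from $H^n(Y,j_!\one)=0$.

The Mayer--Vietoris sequences for the components of $Z$ show that $H^n(Z)$ is filtered by subquotients of
cohomology groups of smooth varieties of dimension at most $d-1$. By (c) its slopes are at most $d-1$, and hence
so are those of $H^n(Y)$.
\end{proof}

\section{The Witt-rationality of $F$-rational varieties}

We now put the previous sections together, starting with the fibres.

\begin{prop}\label{acyclic}
Let $X$ be an $F$-rational variety over a perfect field $k$, and let $\pi:Y\to X$ be a proper birational map from a
normal variety. Assume that some smooth variety, projective over $X$, maps finitely onto $Y$. Then for every perfect
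field $L\supseteq k$ and every $x\in X(L)$, the fibre $Y_x$ satisfies
\[
R\Gamma(Y_x,W\cO)\otimes\QQ=W(L)\otimes\QQ .
\]
\end{prop}

\begin{proof}
The extension $L/k$ is separable, so base change to $L$ preserves normality and smoothness, and also
$F$-rationality \cite[Theorem 3.1]{V}. After passing to components we may therefore assume that $L=k$.
If $d=\dim X\leq1$ then $\pi$ is an isomorphism, so assume that $d\geq2$.

Call a locally closed subset $T\subseteq X$ \emph{good} if $\bH^i(T)\to\bH^i(\pi^{-1}T)$ is an isomorphism for all
$i$. Every affine open set $U\subseteq X$ is good. For $i<d$ the source vanishes by Proposition \ref{cm}, and the target
vanishes by Lemma \ref{cover} and Theorem \ref{vanishing}. For $i=d$ we use Theorem \ref{top}, and for $i>d$ both groups
vanish for reasons of dimension.

Next, every set of the form $T_r=U\cap\{f_1=\dots=f_r=0\}$, with $U$ affine open and $f_j\in\cO(U)$, is good.
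This follows by induction on $r$ from the long exact sequences and the five lemma. Indeed, $T_r$ is closed in
$T_{r-1}$, and its complement is defined by $r-1$ equations in the affine open set $U_{f_r}$.
In particular $\{x\}$ is good, which is the assertion.
\end{proof}

This brings us to the main result.

\begin{thm}\label{main}
Let $X$ be an $F$-rational variety over a perfect field $k$ of characteristic $p$, and let $\pi:Y\to X$ be a
quasi-resolution. There exists an $N$ such that $p^N$ kills $\pi_*W\cO_Y/W\cO_X$ and $R^i\pi_*W\cO_Y$ for all $i>0$.
In particular, $X$ has $W\cO$-rational singularities.
\end{thm}

\begin{proof}
Choose $e$ with $k(Y)^{p^e}\subseteq k(X)$, and let $Y_0$ be the space $Y$ equipped with the sheaf
$\cO_Y\cap k(X)$. Since $\cO_Y^{p^e}\subseteq\cO_{Y_0}\subseteq\cO_Y$, this is a normal variety, and $\pi$ factors as a finite
universal homeomorphism $Y\to Y_0$ followed by a proper birational map $Y_0\to X$. The quotient
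$W\cO_Y/W\cO_{Y_0}$ is killed by $p^e=V^eF^e$, so it suffices to prove the conclusion for $Y_0\to X$.

This map satisfies the hypotheses of Proposition \ref{acyclic}. Hence it satisfies the hypothesis of
Theorem \ref{fibres} over each member of a finite affine open cover of $X$, and that theorem completes the proof.
\end{proof}

\section{Applications and examples}

Our first application is to numbers of rational points.

\begin{cor}\label{points}
Let $X$ be an $F$-rational variety over $\FF_q$ and let $\pi:Y\to X$ be a quasi-resolution. Then
$|\pi^{-1}(x)(\FF_q)|\equiv1\pmod q$ for every $x\in X(\FF_q)$. In particular
$|Y(\FF_q)|\equiv|X(\FF_q)|\pmod q$.
\end{cor}

\begin{proof}
The map $Y\to Y_0$ in the proof of Theorem \ref{main} is bijective on $\FF_q$-points, so we may replace $Y$ with $Y_0$.
In the trace formula for the rigid cohomology of the fibre over $x$, the part of slope $\geq1$ contributes a multiple
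of $q$. By Proposition \ref{acyclic}, the part of slope $<1$ contributes $1$.
\end{proof}

\begin{cor}
Let $X_1$ and $X_2$ be birational projective $F$-rational varieties over a perfect field $k$. Then
\[
H^i(X_1,W\cO)\otimes\QQ\cong H^i(X_2,W\cO)\otimes\QQ
\]
for all $i$, compatibly with Frobenius. If $k=\FF_q$, then $|X_1(\FF_q)|\equiv|X_2(\FF_q)|\pmod q$.
\end{cor}

\begin{proof}
A quasi-resolution of the normalized graph of a birational map from $X_1$ to $X_2$ is a quasi-resolution of both.
Apply Theorem \ref{main} and Corollary \ref{points} to each.
\end{proof}

We end with an example which separates Theorem \ref{main} from its slope zero part. Let $E\subseteq\mathbb{P}^2$ be a
supersingular elliptic curve over an algebraically closed field, let $X$ be the affine cone over $E$, and let
$\pi:Y\to X$ be the blow-up of the vertex. The surface $X$ is normal and Cohen--Macaulay, and it is $\QQ_p$-rational because
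$H^1(E,\mathbb{Z}/p)=0$. However, the fibres of $\pi$ have dimension at most one, so $R^1\pi_*W\cO_Y$ surjects onto
$H^1(E,W\cO_E)$. This is a free module of rank two over the Witt vectors of the ground field, of slope $1/2$.
Thus $X$ is not $W\cO$-rational. The step of our proof which fails for $X$ is (\ref{testelement}): the parameter test
ideal of the cone is a proper ideal.

\end{document}
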